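# Positive Density of Non-vanishing Instanton Numbers for Calabi–Yau Hypersurfaces in Toric Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive proportion of the genus zero instanton numbers are nonzero for every Calabi–Yau threefold in Batyrev's construction with $r\ge2$ toric Kähler parameters. At least $cL^r$ multidegrees of total degree at most $L$ carry a nonzero instanton number, which is the largest possible order of magnitude. This follows from a zero estimate: no polynomial of degree $d$ vanishes on all classes of degree at most $C(d+1)$ that occur in the prepotential. We show that the conifold locus of the mirror, seen in flat coordinates on a suitable sheet, has nondegenerate curvature. We then show that such a branch locus is incompatible with large gaps in the instanton expansion.

## 1. Introduction

Mirror symmetry entered enumerative geometry with the computation of the instanton numbers of the quintic [1]. Batyrev's duality of reflexive polyhedra [2] and the methods of [3,4] carried the computation over to models with several Kähler parameters. Hosono, Lian and Yau [5] explained how the periods at the large radius limit are governed by the toric ideal and the intersection ring. The resulting predictions are now theorems [6,7,8,9]. For each of the 473,800,776 four-dimensional reflexive polyhedra [10], the instanton expansion in the toric parameters can in principle be computed to any given order.

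Much less is known about the expansion as a whole. Its coefficients appear only after the mirror map has been inverted, as sums with heavy cancellation. They take both signs, and many effective classes have instanton number zero. The first question is therefore how many of them survive.

This question also matters in physics, since a nonzero instanton number guarantees a BPS state of the corresponding charge. Motivated by the weak gravity conjecture, Alim, Heidenreich and Rudelius [11] and Gendler, Heidenreich, McAllister, Moritz and Rudelius [12] studied non-vanishing on the cone of movable curves. The computations of [12] found no exception in a large collection of hypersurfaces, up to the degrees reached. Information in unbounded degree has come from special structure, such as the modular forms attached to a fibration [13] or the conifold asymptotics of one-parameter models [1,14].

In this paper we prove a non-vanishing theorem for all multi-parameter toric hypersurfaces. Let $Y$ be the Calabi–Yau threefold attached to any four-dimensional reflexive polyhedron and any maximal projective triangulation. Let $r$ be the dimension of the span of the toric divisors in $H^2(Y,\mathbf Q)$. For a multidegree $\beta\in\mathbf Z_{>0}^r$, write $|\beta|=\sum\beta_i$, let $N_\beta$ be the genus zero Gromov–Witten invariant, and let $n_\beta$ be the instanton number. Precise definitions are in section 2.1.

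> **(1.1) Density theorem.** *If $r\ge2$, there is a constant $c>0$ such that, for all sufficiently large $L$,*
> $$\#\{\beta:\ |\beta|\le L,\ n_\beta\ne0\}\ \ge\ cL^r .$$
> *The same bound holds if we count at most one class on each ray.*

There are at most $L^r$ multidegrees with $|\beta|\le L$, so the exponent is optimal. When $r=h^{1,1}(Y)$, a positive proportion of all effective curve classes have nonzero instanton number. We deduce (1.1) from a stronger statement.

> **(1.2) Zero estimate.** *For every such $Y$, with any $r\ge1$, there is a constant $C$ with the following property. If $P\ne0$ is a complex polynomial of degree at most $d$ in $r$ variables, then $P(\beta)N_\beta\ne0$ for some $\beta$ with $|\beta|\le C(d+1)$.*

The proof follows the principle behind the gap theorems of Fabry and Pólya [15,16]: a very sparse series cannot have a multivalued continuation. Removing terms of a series by differential operators belongs to the same tradition; see [17,18], which build on ideas of Ehrenpreis. The idea that the conifold controls instanton numbers of large degree goes back to [1].

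Two difficulties arise with several parameters. First, branching alone does not force density. The function $\log(1-q_1q_2)$ is branched but is supported on a single ray, and its branch locus is flat in logarithmic coordinates. We must therefore prove that the conifold locus is curved. Second, we do not know the domain of convergence of the prepotential or its nearest singularities. Our estimate avoids this problem because it can use a singularity on any sheet of the analytic continuation.

In section 2 we fix notation, state the mirror theorem and describe the periods near a conifold point. In section 3 we prove the curvature statement, by applying Liouville's theorem to a determinant of Yukawa couplings. In section 4 we convert it into a lower bound for differential operators and prove (1.1) and (1.2). The last section discusses what remains open.

## 2. Toric Hypersurfaces and Their Period Integrals

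### 2.1. Instanton numbers

Let $\Delta^*\subset\mathbf R^4$ be a reflexive polyhedron with integral points $\nu_0=0,\nu_1,\dots,\nu_p$. A maximal projective triangulation defines a toric fourfold that is smooth away from its torus fixed points. A general anticanonical hypersurface $Y$ avoids those points and is a smooth Calabi–Yau threefold [2].

Choose ample integral classes $J_1,\dots,J_r$ that form a basis of the rational span of the toric divisors. For $\beta\in\mathbf Z_{>0}^r$, let $N_\beta$ be the sum of the genus zero Gromov–Witten invariants of the curve classes having degree $\beta_i$ against $J_i$. The instanton numbers are defined by
$$N_\beta=\sum_{k\mid\beta}k^{-3}\,n_{\beta/k}. \tag{2.1}$$
With $K_{ijk}=J_iJ_jJ_k$, the prepotential is
$$F(t)=\frac16\sum K_{ijk}t^it^jt^k+\frac1{(2\pi i)^3}\sum_\beta N_\beta\,e^{2\pi i\beta\cdot t}. \tag{2.2}$$
By the Hodge index theorem, applied to the ample class $\sum J_k$, the matrix $(\sum_kK_{ijk})_{i,j}$ is invertible.

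We may assume that the $\nu_i$ generate $\mathbf Z^4$. Otherwise, pass to the sublattice they generate, say of index $e$. The induced map of toric varieties is étale away from the fixed points, because all cones of dimension at most three are unimodular. It gives an étale cover $Y'\to Y$ of degree $e$, and the spans of the toric divisors correspond under pullback. Every genus zero stable map to $Y$ has $e$ lifts, so $N_\beta(Y')=eN_\beta(Y)$. Thus (1.1) and (1.2) for $Y'$ imply the same statements for $Y$.

### 2.2. The mirror theorem

On the torus $(\mathbf C^*)^4$ consider
$$f_a(x)=a_0+W(x),\qquad W(x)=\sum_{i=1}^p a_ix^{\nu_i}.$$
Let $U\subset\mathbf C^{p+1}$ be the Zariski open set on which $f_a$ is $\Delta^*$-regular. For $a\in U$, Batyrev's construction compactifies $\{f_a=0\}$ to a smooth Calabi–Yau threefold $M_a$, with holomorphic three-form
$$\omega_a=\operatorname{Res}\frac1{f_a}\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_4}{x_4}.$$

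The residues of forms on the ambient space span a polarized subvariation of Hodge structure of $H^3(M_a)$, which contains $\omega_a$. Let $V$ be its complex fibre at a base point, $Q$ the intersection form, and $\Gamma\subset Sp(V,Q)$ the monodromy group. Parallel transport of $\omega_a$ gives the period vector
$$\Pi:\widetilde U\longrightarrow V$$
on the universal cover of $U$.

We use the genus zero mirror theorem in the following form. It is [8, Theorem 6.9] written in coordinates; for the underlying results see [6,7,9].

> **(2.3)** *The series (2.2) converges absolutely on a connected open tube containing all $t$ with sufficiently large imaginary parts. The space $V$ has dimension $2r+2$. It has linear coordinates $X^0,\dots,X^r,F_0,\dots,F_r$ in which $Q$ is a nonzero multiple of $\sum X^I\wedge F_I$. On some nonempty open set $O\subset\widetilde U$ we have $X^0(\Pi)\ne0$, the functions $t^i=X^i(\Pi)/X^0(\Pi)$ define a submersion into the tube, and*
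> $$\frac{F_i(\Pi)}{X^0(\Pi)}=\partial_iF(t),\qquad \frac{F_0(\Pi)}{X^0(\Pi)}=2F(t)-\sum_it^i\partial_iF(t).$$

The usual terms involving $c_2(Y)$ and $\zeta(3)$ have been absorbed into a complex change of coordinates on $V$.

Let $\mathcal W\subset\widetilde U$ be the set where $X^0(\Pi)\ne0$ and $t$ is a submersion. Its complement is a proper analytic subset, so $\mathcal W$ is connected.

By a *normalized period* we mean a function $Z=\ell(\Pi)/X^0(\Pi)$ with $\ell\in V^\vee$. The identity $dZ\wedge dt^1\wedge\dots\wedge dt^r=0$ holds on $O$, hence on $\mathcal W$. So $Z$ is locally a function of $t$ everywhere on $\mathcal W$. In particular its derivatives $\partial_t^\alpha Z$ are well defined holomorphic functions on $\mathcal W$.

### 2.3. Conifold points and the monodromy group

The coefficient $a_0$ does not occur in the restriction of $f_a$ to any proper face of $\Delta^*$. This makes the lines on which only $a_0$ varies particularly simple.

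> **(2.4)** *For $(a_1,\dots,a_p)$ in a nonempty Zariski open set, the line $\{a_0\in\mathbf C\}$ meets the complement of $U$ in a finite nonempty set. At each of these points, $M_a$ has exactly one singularity, an ordinary double point in the torus.*

*Proof.* For general coefficients the restrictions to all proper faces are regular. Then $f_a$ fails to be regular exactly when $-a_0$ is a critical value of $W$.

The pairs $(W,x)$ with $x$ critical for $W$ form a vector bundle of rank $p-4$ over the torus. Its projection to $\mathbf C^p$ is dominant, because $W$ has a minimum on $\mathbf R_{>0}^4$ whenever all $a_i$ are positive. The projection is therefore finite and étale over a Zariski open set, and there all critical points are nondegenerate.

The critical value at a local branch $x(a)$ has gradient $(x(a)^{\nu_i})_i$. These monomials separate the points of the torus. Different branches thus have different gradients, and generically different values. ∎

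We call the points in (2.4) *conifold points*. Near one of them, the period of $\omega_a$ over the vanishing three-sphere is a unit times the critical value of $f_a$. The Picard–Lefschetz formula and the standard expansion at a node [19] give, on any branch,
$$\Pi=\Pi_0+\frac{s\log s}{2\pi i}\,\delta,\qquad s=Q(\Pi,\delta)=Q(\Pi_0,\delta). \tag{2.5}$$
Here $\delta\in V$ is a nonzero multiple of the vanishing class, $s$ is a local coordinate that cuts out the conifold divisor, and $\Pi_0$ is holomorphic across the divisor. Also $\Pi_0\ne0$ on $\{s=0\}$, since $|\int_{M_a}\omega_a\wedge\overline\omega_a|$ has a positive lower limit there by Fatou's lemma.

We also need the following fact, whose proof is a standard monodromy argument.

> **(2.6)** *The group $\Gamma$ is Zariski dense in $Sp(V)$.*

*Proof.* The functions $1$, $t^i$, $\partial_iF$ and $2F-\sum t^i\partial_iF$ are linearly independent, as one sees from their polynomial parts. By (2.3), the values of $\Pi$ span $V$.

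Let $G^0$ be the identity component of the Zariski closure of $\Gamma$, and pass to the finite cover of $U$ with monodromy $\Gamma\cap G^0$. By Deligne's theorem [20, Proposition 1.13], our variation is there a direct sum of complex variations of Hodge structure with irreducible local systems. The line $H^{3,0}$ lies in one summand. Since $\Pi$ spans $V$, there is no other summand. Thus $G^0$ is irreducible on $V$.

By (2.4) and (2.5), $G^0$ contains a nontrivial transvection. A connected irreducible algebraic subgroup of $Sp(V)$ containing a transvection is all of $Sp(V)$ [21, Theorem 1.4]. ∎

## 3. Conifold Locus, Yukawa Coupling and Flat Coordinates

Griffiths transversality gives $Q(\partial_\alpha\Pi,\partial_\beta\Pi)=0$ in any local coordinates on $U$. Hence the Yukawa coupling
$$\mathcal Y_{\alpha\beta\gamma}=Q(\partial_\alpha\Pi,\partial_\beta\partial_\gamma\Pi)$$
is a single-valued holomorphic symmetric tensor on $U$. By (2.3), on $O$ it is a nonzero constant times $X^0(\Pi)^2$ times the pullback of $\partial_i\partial_j\partial_kF$.

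### 3.1. Decay for large $a_0$

> **(3.1)** *There is a ball $B\subset\mathbf C^p$, contained in the open set of (2.4), with the following property. For $(a_1,\dots,a_p)\in B$, every component of $\mathcal Y$ in the coordinates $a_0,\dots,a_p$ tends to zero as $a_0\to\infty$.*

*Proof.* Put $\epsilon=1/a_0$ and $da=da_1\wedge\dots\wedge da_p$. The total space of the affine family is open in $\mathbf C^p\times(\mathbf C^*)^4$, since $\epsilon=-1/W$ on it. On this total space,
$$a_0\omega_a\wedge\frac{d\epsilon}{\epsilon}\wedge da=\pm\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_4}{x_4}\wedge da. \tag{3.2}$$

Apply semistable reduction [22] at the generic point of $\{\epsilon=0\}$. After extracting a root of $\epsilon$ and restricting to a general small ball $B$, we obtain a proper model that is locally the product of $B$ with a semistable degeneration.

The right side of (3.2) is a product of logarithmic differentials and holomorphic forms. It has at most simple poles along the components over $\epsilon=0$. It has no other poles, because $\omega_a$ is holomorphic on the smooth fibres. So $a_0\omega_a$ is a relative logarithmic three-form on the model.

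Such a form defines a section of the canonical extension of the cohomology bundle [23]. Its periods are polynomials in $\log\epsilon$, of degree at most three, with holomorphic coefficients. After shrinking $B$, we obtain
$$\Pi=O\big(|a_0|^{-1}\log^3|a_0|\big)$$
uniformly on $B$ and on every sector of bounded opening. Cauchy's estimates give the same bound for the first and second derivatives, on a smaller ball and smaller sectors. Since $\mathcal Y$ is single-valued, the assertion follows. ∎

### 3.2. Curvature of the conifold locus

Let $\mathcal D\subset V\setminus\{0\}$ be the germ of a smooth cone at a point $\Pi_*$, with tangent space $T$. If $\varphi\in V^\vee$ vanishes on $T$, then $\varphi|_{\mathcal D}$ has a critical point at $\Pi_*$. By homogeneity, the radial direction lies in the kernel of its Hessian. We call $\varphi$ *nondegenerate* if this Hessian has the largest possible rank, $\dim T-1$.

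> **(3.3)** *There is a conifold point $a_*$ near which $\Pi_0|_{s=0}$ is a submersion onto the germ of a smooth $r$-dimensional cone $\mathcal D$. If $T$ is its tangent space at $\Pi_*=\Pi_0(a_*)$, then $T\oplus\mathbf C\delta$ is Lagrangian, and some linear form vanishing on $T$ is nondegenerate.*

*Proof.* We first find a determinant with a pole at a conifold point. The function $\det(\sum_k\partial_i\partial_j\partial_kF)$ tends to $\det(\sum_kK_{ijk})\ne0$ at the large radius limit. It is therefore not identically zero on $t(O)$. So there are constant vectors $v,e_1,\dots,e_r\in\mathbf C^{p+1}$ for which
$$D(a)=\det\big(\mathcal Y_a(v,e_i,e_j)\big)_{1\le i,j\le r}$$
is not identically zero on $U$.

Choose a line $\{a_0\in\mathbf C\}$ over a point of $B$ on which $D\not\equiv0$. On this line $D$ is holomorphic away from the conifold points by (2.4), and it tends to zero at infinity by (3.1). By Liouville's theorem, it is unbounded near some conifold point.

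Take local coordinates $(s,y)$ near that point. Differentiating $Q(\Pi_0,\delta)=s$ gives
$$Q(\partial_s\Pi_0,\delta)=1,\qquad Q(\partial_y\Pi_0,\delta)=0,\qquad Q(\partial_\alpha\partial_\beta\Pi_0,\delta)=0. \tag{3.4}$$
Substituting (2.5) into the definition of $\mathcal Y$, we find
$$\mathcal Y=\mathcal Y^0+\frac{ds^3}{2\pi i\,s},\qquad \mathcal Y^0_{\alpha\beta\gamma}=Q(\partial_\alpha\Pi_0,\partial_\beta\partial_\gamma\Pi_0),$$
with $\mathcal Y^0$ holomorphic. Put $G_{ij}=\mathcal Y^0(v,e_i,e_j)$ and $\sigma_i=ds(e_i)$. Then
$$D=\det G+\frac{ds(v)}{2\pi i\,s}\ \sigma^{\mathsf T}\operatorname{adj}(G)\,\sigma .$$

Since $D$ is unbounded, $\sigma^{\mathsf T}\operatorname{adj}(G)\sigma$ does not vanish identically on $\{s=0\}$. Where it is nonzero, $G$ is nondegenerate on the hyperplane $\ker\sigma$. At such a point the form $\mathcal Y^0(v,\cdot,\cdot)$ has rank at least $r-1$ on the tangent space of the divisor.

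Choose such a point $a_*$ at which $\Pi_0|_{s=0}$ also has locally constant rank. The image is then a smooth germ $\mathcal D$. It is a cone, because $\Pi(\lambda a)=\lambda^{-1}\Pi(a)$. Its tangent space $T$ is spanned by the vectors $\partial_y\Pi_0(a_*)$.

The identity $Q(\partial_\alpha\Pi,\partial_y\Pi)=0$ and (3.4) give
$$Q(\partial_\alpha\Pi_0,\partial_y\Pi_0)=0 \tag{3.5}$$
for every coordinate direction $\alpha$. So $T+\mathbf C\delta$ is isotropic. The vector $\partial_s\Pi_0(a_*)$ is orthogonal to $T$ but not to $\delta$, so $\delta\notin T$. It follows that $\dim T\le r$.

Finally set $\varphi=Q(\partial_v\Pi_0(a_*),\,\cdot\,)$. It vanishes on $T$ by (3.5). The Hessian of $\varphi(\Pi_0(0,y))$ at $a_*$ is the restriction of $\mathcal Y^0(v,\cdot,\cdot)$ to the divisor. Its rank is at least $r-1$ and at most $\dim T-1$. Hence $\dim T=r$, the space $T\oplus\mathbf C\delta$ is Lagrangian, and $\varphi$ is nondegenerate. ∎

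**Example: $X_8(2,2,2,1,1)$.** Use the rescaled coordinates $\bar x,\bar y$ of [3,4], and put $\mathrm{dis}=(1-\bar x)^2-\bar x^2\bar y$. Varying $a_0$ varies $\bar x$ with $\bar y$ fixed. The couplings of $a_0\omega_a$ along the logarithmic vector fields are
$$\mathcal Y_{111}=\frac8{\mathrm{dis}},\qquad \mathcal Y_{112}=\frac{4(1-\bar x)}{\mathrm{dis}},\qquad \mathcal Y_{122}=\frac{2\bar y(2\bar x-1)}{(1-\bar y)\,\mathrm{dis}}.$$
Thus
$$\mathcal Y_{111}\mathcal Y_{122}-\mathcal Y_{112}^2=-\frac{16}{(1-\bar y)\,\mathrm{dis}}.$$
The double pole cancels because the polar part has rank one. The simple pole that remains expresses the curvature in (3.3).

### 3.3. The vanishing period in flat coordinates

We now choose a sheet over $a_*$. For $\gamma\in Sp(V)$, consider the following conditions.

(a) $X^0(\gamma\Pi_*)\ne0$.

(b) The forms $X^0\circ\gamma,\dots,X^r\circ\gamma$ restrict to a basis of the dual of $T\oplus\mathbf C\delta$.

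(c) The linear combination of these forms that vanishes on $T$, unique up to scale by (b), is nondegenerate.

These conditions define a Zariski open subset of $Sp(V)$. To see that it is nonempty, use (3.3) to choose a nondegenerate $\varphi$. Perturbing it among the forms that vanish on $T$, we can arrange $\varphi(\delta)\ne0$. Then $\varphi$ lies in a Lagrangian subspace of $V^\vee$ complementary to the annihilator of $T\oplus\mathbf C\delta$. Since $Sp(V)$ acts transitively on Lagrangian subspaces, (b) and (c) can be satisfied. Condition (a) also defines a nonempty open set, and $Sp(V)$ is irreducible.

By (2.6), some $\gamma\in\Gamma$ satisfies all three conditions. We pass to the corresponding sheet of $\widetilde U$ and keep the notation (2.5). Thus (a)–(c) now hold with $\gamma=1$.

Restrict to a slice through $a_*$ with coordinates $(s,y')\in\mathbf C\times\mathbf C^{r-1}$, chosen so that $y'\mapsto[\Pi_0(0,y')]$ parametrizes $\mathbf P\mathcal D$. With an independent variable $w$, consider the holomorphic equations
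$$t^i=\frac{X^i(\Pi_0(s,y')+w\delta)}{X^0(\Pi_0(s,y')+w\delta)},\qquad i=1,\dots,r.$$
Let $t_*$ be the value at $w=s=y'=0$. By (a), (b) and the implicit function theorem, we can solve for $w$ and $y'$:
$$w=h(t)+s\,k(t,s),\qquad y'=y'(t,s),\qquad dh(t_*)\ne0 .$$

Put $z=-2\pi i\,h(t)$. The hypersurface $H=\{z=0\}$ is the image of $\mathbf P\mathcal D$. By (c), an affine equation of its tangent hyperplane at $t_*$ restricts to $H$ with a nondegenerate critical point.

The actual periods are obtained by setting $w=(s\log s)/2\pi i$. Writing $s=z/\tau$, this equation becomes
$$\tau=-\log z+\log\tau+2\pi i\,k(t,z/\tau). \tag{3.6}$$
Let $\mathcal S$ be the set of points $t$ near $t_*$ with $z(t)\ne0$, together with a choice of $\log z$ satisfying $|\arg z|<2\pi$. On $\mathcal S$, the right side of (3.6) is a contraction of the disc $|\tau+\log z|\le\frac12|\log z|$. Its fixed point is holomorphic on $\mathcal S$ and satisfies $\tau=-(1+o(1))\log|z|$ as $t\to t_*$.

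We obtain in this way a holomorphic section $\mathcal S\to\widetilde U$ of the map $t$. The map $t$ is submersive along any section, so the image lies in $\mathcal W$.

Over a point with $\operatorname{Re}z<0$ there are two points of $\mathcal S$. We label them $\pm$ according to the sign of $\arg z$. Equation (3.6) gives $\tau^+-\tau^-=-2\pi i+o(1)$, and therefore
$$s^+-s^-=(2\pi i+o(1))\,\frac{z}{\log^2|z|}.$$
Along our section, the normalized period $Z=Q(\Pi,\delta)/X^0(\Pi)$ equals $s\,g(t,s)$, where $g$ is holomorphic and $g(t_*,0)\ne0$. We have proved the following.

> **(3.7)** *There are a normalized period $Z$ and a section $\mathcal S\to\mathcal W$ as above, with these properties.*
>
> *(i) For $\mu_0=dz(t_*)$, the restriction of $\mu_0\cdot(t-t_*)$ to $H=\{z=0\}$ has a nondegenerate critical point at $t_*$.*
>
> *(ii) The function $Z$ is bounded on $\mathcal S$. For some $c_0\ne0$, as $t\to t_*$ with $\operatorname{Re}z<0$,*
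> $$Z^+-Z^-=(c_0+o(1))\,\frac z{\log^2|z|}.$$

## 4. Applications to the Instanton Expansion

### 4.1. A lower bound for differential operators

For a polynomial $R(\xi)=\sum R_\alpha\xi^\alpha$ in $r$ variables, put
$$\|R\|_\lambda=\sum_\alpha|R_\alpha|\,\lambda^{|\alpha|},$$
and write $R(\partial)$ for the corresponding operator in $t$. In this section all constants are independent of $R$ and of its degree.

Suppose $\deg R\le m$, with $m\ge1$. Cauchy's estimates and the inequality $\alpha!\le m^{|\alpha|}$ give, on every compact set $\Sigma'\subset\mathcal W$,
$$\max_{\Sigma'}|R(\partial)Z|\le C(\Sigma')^m\,\|R\|_m. \tag{4.1}$$
The curvature of $H$ yields the opposite inequality.

> **(4.2)** *There are a compact set $\Sigma\subset\mathcal S$ and a constant $C_0$ such that, for all $m\ge1$ and all $R$ of degree at most $m$,*
> $$\max_\Sigma|R(\partial)Z|\ge C_0^{-m}\,\|R\|_m .$$

*Proof.* We integrate against exponentials whose directions are conormal to $H$. By (3.7)(i), these directions fill an open set, on which no polynomial can be uniformly small.

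*The contours.* Let $\mu$ range over a small closed polydisc $\mathcal N\subset\mathbf C^r$ centred at $\mu_0$. By (3.7)(i), the function $\mu\cdot t$ has a nondegenerate critical point $t_\mu$ on $H$. The holomorphic Morse lemma with parameters provides coordinates $u_1,\dots,u_{r-1}$ on $H$ in which
$$\mu\cdot(t-t_\mu)=-\sum u_j^2 .$$
Extend the $u_j$ off $H$ by a fixed holomorphic retraction, and put
$$\zeta=\mu\cdot(t-t_\mu)+\sum u_j^2 .$$
Then $\zeta/z$ is holomorphic and equals $1$ at $(t_*,\mu_0)$. In particular $(\zeta,u)$ are coordinates, and $dt=\mathcal J\,d\zeta\wedge du$ with $\mathcal J\ne0$, where $dt=dt^1\wedge\dots\wedge dt^r$.

For small $\rho>0$, let $\mathcal C_\mu\subset\mathcal S$ be the chain
$$\zeta=\rho e^{i\phi},\quad -\pi\le\phi\le\pi,\qquad u\in\mathbf R^{r-1},\quad |u|^2\le2\rho .$$
The union $\Sigma$ of these chains is compact in $\mathcal S$. For $\lambda\ge1$ put
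$$E=e^{\lambda\mu\cdot(t-t_\mu)}=e^{\lambda(\zeta-\sum u_j^2)}.$$
On the boundary of the chain, either $\zeta=-\rho$ or $|u|^2=2\rho$. Thus
$$|E|\le e^{\rho\lambda}\ \text{ on }\mathcal C_\mu,\qquad |E|\le e^{-\rho\lambda}\ \text{ on }\partial\mathcal C_\mu . \tag{4.3}$$

*The integral of $Z$.* Since $Z$ is bounded, we may collapse the $\zeta$-circle onto the two sides of the negative axis:
$$I:=\int_{\mathcal C_\mu}ZE\,dt=\int_{|u|^2\le2\rho}\int_{-\rho}^0(Z^--Z^+)\,\mathcal J\,e^{\lambda(\zeta-|u|^2)}\,d\zeta\,du .$$
By (3.7)(ii), we can fix $\rho$ and $\mathcal N$ so small that, on the domain of integration,
$$(Z^--Z^+)\,\mathcal J=c'\,\frac{|\zeta|}{\log^2|\zeta|}\,(1+\vartheta),\qquad |\vartheta|\le\tfrac12,$$
with a constant $c'\ne0$. Take the real part of $I/c'$ and use $|\zeta|/\log^2|\zeta|\ge|\zeta|^2$. This gives
$$|I|\ge c_1\lambda^{-r-3} \tag{4.4}$$
with $c_1>0$, uniformly for $\mu\in\mathcal N$ and $\lambda\ge1$.

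*Integration by parts.* For $g$ holomorphic near $\mathcal C_\mu$, Stokes' formula reads
$$\int_{\mathcal C_\mu}(\partial_jg)E\,dt=-\lambda\mu_j\int_{\mathcal C_\mu}gE\,dt+\int_{\partial\mathcal C_\mu}gE\ \iota_{\partial_j}dt .$$
Suppose $\lambda\ge m$, and apply this formula $|\alpha|$ times to $\partial^\alpha Z$. On $\Sigma$, a derivative of $Z$ of order $k\le m$ is bounded by $C_1(C_1m)^k\le C_1(C_1\lambda)^k$. By (4.3), the boundary terms therefore sum to at most $C_2^m\lambda^{|\alpha|}e^{-\rho\lambda}$ in absolute value. Summing over $\alpha$, we obtain
$$\Big|\int_{\mathcal C_\mu}(R(\partial)Z)E\,dt-R(-\lambda\mu)\,I\Big|\le C_2^m\,e^{-\rho\lambda}\,\|R\|_\lambda . \tag{4.5}$$

*The choice of $\mu$ and $\lambda$.* For any polynomial of degree at most $m$, the sum of the absolute values of its coefficients is at most $C_3^m$ times its maximum on $\mathcal N$. This follows by applying Cauchy's estimates at $\mu_0$ and re-expanding at the origin. We can thus choose $\mu\in\mathcal N$ with
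$$|R(-\lambda\mu)|\ge C_3^{-m}\|R\|_\lambda .$$
Together with (4.3)–(4.5), this gives
$$C_4\,e^{\rho\lambda}\max_\Sigma|R(\partial)Z|\ \ge\ \big(c_1C_3^{-m}\lambda^{-r-3}-C_2^me^{-\rho\lambda}\big)\,\|R\|_\lambda .$$

Take $\lambda=Am$ with a sufficiently large constant $A\ge1$. Then, for every $m\ge1$, the second term in parentheses is at most half the first. Since $\|R\|_\lambda\ge\|R\|_m$, the assertion follows. ∎

### 4.2. Proof of the zero estimate

By (2.2) and (2.3), on $O$ the function $Z$ has the expansion
$$Z=Z_{\rm cl}(t)+\sum_\beta N_\beta\,\ell_\beta(t)\,e^{2\pi i\beta\cdot t}. \tag{4.6}$$
Here $Z_{\rm cl}$ is a polynomial of degree at most three, and each $\ell_\beta$ is an affine function of $t$ with coefficients of size $O(|\beta|)$.

Let $Z_{>L}$ be the part of the sum with $|\beta|>L$. The tube of absolute convergence is open. So on a fixed small polydisc in $t(O)$ we have
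$$|Z_{>L}|\le C_5\,e^{-\eta L}$$
for some $\eta>0$ and all $L$.

Suppose that $P\ne0$ has degree at most $d$, and that $P(\beta)N_\beta=0$ whenever $|\beta|\le L$. Put $m=2d+4$, and let $R$ be the scalar multiple of
$$\xi_1^4\,P(\xi/2\pi i)^2$$
with $\|R\|_m=1$.

The factor $\partial_1^4$ annihilates $Z_{\rm cl}$. The factor $P(\partial/2\pi i)^2$ annihilates $\ell_\beta(t)e^{2\pi i\beta\cdot t}$ whenever $P(\beta)=0$. Hence $R(\partial)Z=R(\partial)Z_{>L}$ on $O$. Cauchy's estimates now give, on a fixed nonempty open set $O_0\Subset O$,
$$\sup_{O_0}|R(\partial)Z|\le C_6^m\,e^{-\eta L}. \tag{4.7}$$

Regard $\Sigma$ as a compact subset of the connected manifold $\mathcal W$. We can reach all of $\Sigma$ from $O_0$ along finitely many chains of coordinate balls. Applying the three circles theorem along these chains gives a compact set $\Sigma'\subset\mathcal W$ and a number $\theta\in(0,1)$ such that
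$$\max_\Sigma|g|\le\Big(\sup_{O_0}|g|\Big)^\theta\Big(\max_{\Sigma'}|g|\Big)^{1-\theta}$$
for every holomorphic function $g$ on $\mathcal W$.

Take $g=R(\partial)Z$. By (4.1), (4.2) and (4.7),
$$C_0^{-m}\le\big(C_6^me^{-\eta L}\big)^\theta\,C(\Sigma')^{m(1-\theta)} .$$
Taking logarithms gives $L\le C_7(2d+4)$, with $C_7$ independent of $P$. This proves (1.2) for any $C>4C_7$. ∎

### 4.3. Proof of the density theorem

Write
$$S_N(L)=\#\{|\beta|\le L:\ N_\beta\ne0\},\qquad S_n(L)=\#\{|\beta|\le L:\ n_\beta\ne0\}.$$
The polynomials of degree at most $d$ form a space of dimension $\binom{d+r}r$. Any smaller number of points lies in the zero set of a nonzero one. Therefore (1.2) implies
$$S_N\big(C(d+1)\big)\ge\binom{d+r}r\qquad\text{for all }d\ge0 .$$
Consequently $S_N(L)\ge c_2L^r$ for some $c_2>0$ and all large $L$.

It remains to remove multiple covers. By (2.1), if $N_\beta\ne0$, then $\beta=k\beta'$ for some $\beta'$ with $n_{\beta'}\ne0$. Since $S_n(x)\le x^r$, for every positive integer $k_0$ we have
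$$c_2L^r\le\sum_{k\ge1}S_n(L/k)\le k_0\,S_n(L)+L^r\sum_{k>k_0}k^{-r}.$$
Because $r\ge2$, we can choose $k_0$ so that the last sum is at most $c_2/2$. Then $S_n(L)\ge c_3L^r$, with $c_3=c_2/(2k_0)$.

Finally, choose $k_1$ with $\sum_{k>k_1}k^{-r}\le c_3/2$. At most $c_3L^r/2$ of the classes counted by $S_n(L)$ are divisible by an integer greater than $k_1$. Each ray contains at most $k_1$ of the remaining classes. These classes therefore lie on at least $c_3L^r/(2k_1)$ different rays, which proves (1.1). ∎

## 5. Conclusion and Discussions

We have shown that the instanton expansion of every multi-parameter toric Calabi–Yau threefold hypersurface has support of positive lower density. No fibration, convexity or smoothness of the ambient space is needed. The result thus covers all three types of models distinguished in [5].

Beyond the mirror theorem, toric geometry entered through one fact. The mirror family is swept out by affine lines that meet only nodal fibres and along which the periods tend to zero. On such a line a determinant of Yukawa couplings must have a pole, and this pole forces the curvature of the conifold locus. The same proof applies to any mirror family that satisfies (2.3), (2.4) and (3.1).

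The theorem falls short of the full expectation of [11,12]. It does not locate the nonzero classes inside the movable cone, it does not produce an infinite tower on a prescribed ray, and it gives no explicit value of $c$. When $Y$ has non-toric divisors, it concerns sums over classes with the same toric degrees. For $r=1$ the zero estimate holds, but section 4.3 does not separate instanton numbers from multiple covers.

The first limitations come from using a conifold point on an arbitrary sheet, which proves that many terms are present but does not say which ones. To obtain asymptotics along individual rays by this approach, one would have to determine which conifold branches contribute to a given Fourier coefficient.
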